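\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}

\title{Rogers' covering bound is asymptotically sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest translative covering density of a convex body in $\R^n$ is $n\ln n+O(n\ln\ln n)$. Thus the leading term in the bound of Rogers, and in its generalization by Nasz\'odi, cannot be lowered. Previously, only the order of magnitude was known. We also improve these bounds for convex bodies of small surface area: under the logarithms, the dimension may be replaced by the isoperimetric quotient.

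The main new tool is a family of random convex cuts that are sensitive, on all scales, to the distance of a point from the walls of the body.
\end{abstract}

\maketitle

\section{Introduction}

For a convex body $K$ in $\R^n$, let $\theta(K)$ be the infimum of the densities of coverings of $\R^n$ by translates of $K$. Let $\Theta_n$ be the supremum of $\theta(K)$ over all such bodies. Rogers \cite{Ro57} proved that, for $n\ge3$,
\begin{equation}\label{eq:rogers}
\Theta_n\le n\ln n+n\ln\ln n+5n.
\end{equation}
Nasz\'odi \cite{Na14} derived this from an inequality between covering numbers and fractional covering numbers. His inequality gives, for any bounded measurable $K$ and any origin-symmetric convex body $T$,
\begin{equation}\label{eq:naszodi}
\theta(K)\le\frac{\vol K}{\vol(K\sim T)}
\left(1+\ln\frac{\vol(K\sim \frac12T)}{\vol(\frac12T)}\right),
\end{equation}
where $K\sim T=\{x: x+T\subseteq K\}$. For a convex body, the best choice of $T$ yields $(1+o(1))n\ln n$. Our first result improves on this for round bodies.

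\begin{thm}\label{thm:upper}
Let $n\ge2$, let $K\subset\R^n$ be a convex body, and let $q$ be its surface area divided by $(\vol K)^{(n-1)/n}$. Then
\[
\theta(K)\le n\ln q+n\ln\ln q+5n.
\]
\end{thm}

The density $\theta$ is affine invariant, and every convex body has an affine image with $q=O(n)$, by a theorem of Ball \cite{Ba91}. So Theorem~\ref{thm:upper} contains \eqref{eq:rogers} up to $O(n)$. It halves the leading term when $q=n^{1/2+o(1)}$, as for the ball and the cross-polytope.

Our main result is that no such gain is possible for all convex bodies.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every large $n$, some convex body $K\subset\R^n$ satisfies
\[
\theta(K)\ge n\ln n-Cn\ln\ln n.
\]
Consequently, $\Theta_n=n\ln n+O(n\ln\ln n)$.
\end{thm}

In particular, the coefficient $1$ of the logarithm in \eqref{eq:naszodi} is optimal even for convex bodies. The lower bound also applies to lattice coverings. We do not determine the coefficient of $n\ln\ln n$, and our bodies are not centrally symmetric.

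Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:main} in Section~\ref{sec:lower}.

\section{History}

G.~Fejes T\'oth \cite{FT09} reduced the term $5n$ in \eqref{eq:rogers} to $n+o(n)$. For the Euclidean ball, Dumer \cite{Du07} obtained $(\frac12+o(1))n\ln n$, and Coxeter, Few and Rogers \cite{CFR} gave a lower bound of order $n$.

Bukh, Gao, Liu, Pikhurko and Sun \cite{BGLPS} studied coverings of a torus by independent random translates. They showed that this method needs density $(\frac12-o(1))n\ln n$ for every convex body, and $(1-o(1))n\ln n$ for the cube. Theorem~\ref{thm:upper} uses the same model. Its proof counts uncovered vertices, as is classical in fixed dimension, cf.\ Janson \cite{Ja86}.

Li and Liu \cite{LL26} found centrally symmetric bodies whose lattice covering density is at least $cn\ln n$. The closest earlier result extends this to all translative coverings.

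\begin{thm}[OpenAI \cite{OA26}]
There is an absolute constant $c>0$ such that, for every large $n$, some centrally symmetric convex body $K\subset\R^n$ has $\theta(K)>cn\ln n$.
\end{thm}

The constant $c$ is not optimized there. We follow the general plan of these two papers. Cutting a body by a Poisson process, and removing a group of nearby points by one cut, come from \cite{LL26}. Localizing an arbitrary covering, rounding it, and taking a union bound over the resulting patterns come from \cite{OA26}.

Random slabs treat two points as independent only when their distance is at least about $n^{-1/2}$ times the radius of the body. This provides at most $n^{n/2+o(n)}$ independent places to look for a hole, whereas the constant $1$ requires $n^{n-o(n)}$. The new ingredients are the cuts that supply these places, and Lemmas~\ref{lem:good} and~\ref{lem:count}, which show that no arrangement of translates can make them strongly dependent.

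\section{Preliminaries}

The letters $c,C$ denote positive absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm and for cardinality, and $\B(x,r)$ for a Euclidean ball.

In the definition of $\theta$, it suffices to consider periodic sets $X$ of translation vectors, that is, finite unions of cosets of a lattice (see \cite[Appendix]{OA26}). If $X$ has $D$ points per unit volume and $y$ is uniform modulo the lattice, then
\begin{equation}\label{eq:avg}
\EE\sum_{x\in X}f(y-x)=D\int f\qquad(f\ge0).
\end{equation}
If $f$ also depends periodically on $x$, the right side is averaged over $x$.

We use Mecke's formula and Harris' inequality for Poisson processes \cite{LP}. The latter says that increasing events are positively correlated. We also use concentration of measure \cite{Le}: a $1$-Lipschitz function of a standard Gaussian vector in $\R^d$, or of a uniform point of the sphere of radius $\sqrt d$, differs from its median by more than $r$ with probability at most $Ce^{-cr^2}$.

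\begin{lem}[Finner \cite{Fi92}]
Let $f_1,\dots,f_m\ge0$ be functions of finitely many independent random elements, each of which affects at most $r\ge1$ of the functions. Then $\EE\prod f_h\le\prod(\EE f_h^r)^{1/r}$.
\end{lem}

If $I=\sum I_h$ is a sum of indicators with this dependence, the choice $f_h=e^{-I_h/r}$ gives the standard consequence
\begin{equation}\label{eq:finner}
\PP(I\le\EE I/4)\le\exp(-\EE I/(4r)).
\end{equation}

\section{Proof of the upper bound}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By approximation from inside and scaling, we may assume that $K$ is a polytope of volume $1$. The isoperimetric inequality gives $q\ge2\sqrt n>e$. By the Minkowski--Hlawka theorem and the Rogers--Shephard inequality (see \cite{Ro64}), there is a lattice $\Lambda$ with $1\le\det\Lambda\le4^n$ such that the sets $K+x$, $x\in\Lambda$, are disjoint.

Drop translates of $K$ on $\R^n/\Lambda$ by a Poisson process of rate $1$ per unit volume and unit time. Let $U_r$ be the uncovered set at time $r$. Almost surely it is eventually empty. A translate that completes the covering arrives at rate $\vol\{x:U_r\subseteq K+x\}\le1$. Hence
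\begin{equation}\label{eq:last}
\PP(U_\rho\ne\emptyset)\le\int_\rho^\infty
\PP(\emptyset\neq U_r\subseteq K+x\text{ for some }x)\,dr.
\end{equation}

On the event in the integral, lift $U_r$ to a bounded set $U\subset\R^n$. Let $y$ be an extreme point of the closed convex hull of $U$. It is interior to no translate. A point of $U$ close to $y$ violates, for each translate containing $y$, the inequality of some facet through $y$. The points that violate all the chosen inequalities form a nonempty open cone, which near $y$ lies in $U$. Since $y$ is extreme, the normals of these facets span $\R^n$. Thus $y$ lies on facets of $n$ different translates, with independent normals.

Let $\nu_1,\dots,\nu_n$ be the normals at independent uniform boundary points of $K$. By Mecke's formula, the expected number of such points $y$ is at most
\[
\det\Lambda\cdot\frac{(rq)^n}{n!}\,e^{-r}\,\EE|\det(\nu_1,\dots,\nu_n)|
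\le e^{-r}\left(\frac{4\sqrt e\,rq}{n}\right)^n.
\]
Here we used $\EE\det(\nu_1,\dots,\nu_n)^2=n!\det\EE\nu_1\nu_1^{\top}\le n!\,n^{-n}$.

Take $\rho=n(\ln q+\ln\ln q+4.5)$, so that $2n\le\rho\le6n\ln q$. Then \eqref{eq:last} is at most
\[
2e^{-\rho}(4\sqrt e\,\rho q/n)^n\le2(24e^{-4})^n<1/2.
\]
With probability at least $1/2$, the number of translates at time $\rho$ is at most $\rho\det\Lambda+1$. Hence $\theta(K)\le\rho+1$.
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}

Let $n$ be large, and put
\begin{gather*}
\ell=\ln n,\quad k=\lceil\ell^{16}\rceil,\quad L=k^3,\quad
\eta=L^{-3},\quad\delta=L^{-8},\\
J=\lceil\delta n/k^2\rceil,\quad d=n-J(k+1),\quad
\rho=n\ell-C_0n\ln\ell.
\end{gather*}
The large constant $C_0$ is chosen in Lemma~\ref{lem:cell}, and no other constant depends on it. Note that $\ln L=O(\ln\ell)$, $Jk=o(\delta n)$ and $d\ell=n\ell-o(n)$. Set $V_0=(2\pi e)^{d/2}$. A ball of radius $r\sqrt d$ in $\R^d$ has volume between $V_0r^d/d$ and $V_0r^d$. The letters $\gamma,\gamma'$ denote independent standard Gaussian vectors in $\R^d$.

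We write $z\in\R^n$ as $z=(a,b,t)$, with $a\in\R^d$, $b=(b_1,\dots,b_J)\in(\R^k)^J$ and $t\in\R^J$. The pair $(b_i,t_i)$ is the $i$th \emph{block}. We identify $\R^d$ with the subspace $b=t=0$.

We first construct a random body. Then we show that, for a fixed thin arrangement, a small cube in $\R^d$ has a fair chance of containing a hole. Finally, we find enough nearly independent cubes to defeat all arrangements at once.

\subsection{The random body}

A \emph{type} is a pair $(i,\eps)$ with $1\le i\le J$ and $\eps\in\{-1,1\}^k$. We fix vectors $u_{i,\eps}\in\R^d$ of length at most $2$ such that
\begin{equation}\label{eq:det}
\det A^\top A\ge4^{-d}
\end{equation}
whenever the rows of $A$ are the vectors of $2d$ distinct types.

Independent copies of $\gamma/\sqrt d$ have these properties with high probability. Indeed, $\det A^\top A$ is then a product of independent variables $\chi_m^2/d$, $d<m\le2d$, and $\EE(\chi_m^2/d)^{-d/4}\le3^{d/4}$. So \eqref{eq:det} fails with probability at most $(3/4)^{d^2/4}$, while there are only $e^{O(kd)}$ choices of $A$.

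Define a norm on $\R^d$, with unit ball $B$, by
\[
\|a\|=\max\Big\{|a|/\sqrt d,\ \max_{i,\eps}|\ip{u_{i,\eps}}a|\Big\}.
\]
By concentration and a union bound, $\|\gamma\|\le k/2$ with probability $1-o(1)$. The same holds for a uniform point of $\B(o,r)$, $r\le\sqrt d$.

\begin{lem}\label{lem:cover}
Let $A$ be as in \eqref{eq:det}, or the identity matrix, and let $r>0$. Then $\{a:|Aa|\le r\sqrt{2d}\}$ is covered by $C^d$ translates of $krB$.
\end{lem}

\begin{proof}
Let $S=\{a:\|a\|\le kr/2,\ |Aa|\le6r\sqrt d\}$. As $\EE|A\gamma|^2\le8d$, we have $\PP(r\gamma\in S)\ge1/2$, so $\vol S\ge r^d$. Take a maximal family of disjoint translates of $S$ centered in the given ellipsoid. They lie in $\{|Aa|\le8r\sqrt d\}$, which has volume at most $(Cr)^d$. The corresponding translates of $2S\subseteq krB$ cover the ellipsoid.
\end{proof}

The walls of our body are given by the \emph{slacks} $s_i=t_i-g_i$, where
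\[
g_i=\frac1k\max\Big\{0,\ \max_\eps\big(\ip{\eps}{b_i}+L^{-3}\ip{u_{i,\eps}}a\big)\Big\}.
\]
The slacks are concave, so $\mathcal D=\{z:s_i\ge0\text{ for all }i\}$ is convex. The change of variables $(a,b,t)\mapsto(a,b,s)$ preserves volume. Put
\[
\phi(s)=L^{-2}\max\{0,-\ln(s+1/n)\},\qquad\psi(x)=\ln\frac{1+e^x}2,
\]
and define the following convex functions on $\mathcal D$:
\begin{gather*}
e_i=\tfrac12|b_i|^2+t_i+L\psi(\phi(s_i)),\qquad
E'=J\|a\|+\sum_ie_i,\\
E=\tfrac12|a|^2+E',\qquad\lambda=L\exp\big((E-d/2)/L\big).
\end{gather*}
Observe that $0\le L\psi(\phi(s_i))\le1$. Let $p=e^{-\lambda}$ on $\mathcal D$ and $p=0$ elsewhere, and let $V=\int p$. Set
\[
K_1=\{z\in\mathcal D:\lambda\le10L,\ E'\le\delta n\},\qquad
K_0=\{z\in K_1:\lambda\ge L/10\}.
\]
On $K_1$ we have $\|a\|\le k^2\le L$, $|a|^2\le d+5L$, and
\[
(b,t)\in Z:=\Big\{(b,t):\text{all }t_i\ge0,\ \tfrac12|b|^2+\sum t_i\le\delta n\Big\}.
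\]
Here $\vol Z\le e^{\delta n}(2\pi)^{Jk/2}\le e^{2\delta n}$. On $K_0$, moreover, $|a|^2\ge d-3\delta n$.

\begin{lem}\label{lem:vol}
We have
\begin{gather*}
V\ge V_0e^{-\delta n},\qquad\vol(K_1\setminus K_0)\le e^{-L}V,\qquad
\int_{K_1}p\ge(1-1/n)V,\\
\vol(K_1+rB)\le e^{2rn+10L}V\qquad(r\ge0).
\end{gather*}
\end{lem}

\begin{proof}
Let $v(r)=\vol\{\lambda\le r\}$, so $v(r)\le e^rV$. The points with $|a|^2\le d-4Jk$, $\|a\|\le k$, $b\in[-1,1]^{Jk}$ and $s\in[0,1]^J$ have $E\le d/2$. This gives $V\ge V_0e^{-4Jk}$.

For $\kappa\ge1$, the map $(a,b,s)\mapsto(\kappa a,\kappa b,s)$ multiplies $E$ by at most $\kappa^2$ and volume by at least $\kappa^d$. Hence $v(L)\ge10^Lv(L/10)$, and $v(L/10)\le e^{-L}V$.

At $z_0=(0,0,(1,\dots,1))$ we have $E=J$. Dilating about $z_0$ and using convexity gives $v(r)\le(r/L)^{3L}v(L)$ for $r\ge L$. Therefore
\[
\int_{\lambda>10L}p\le\int_{10L}^\infty e^{-r}v(r)\,dr\le e^{-L}V.
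\]
The set where $\lambda\le10L$ and $E'>\delta n$ has volume at most
\[
\int_{\mathcal D}e^{d/2+3L-E+(E'-\delta n)/2}
\le V_0C^{Jk}e^{3L-\delta n/2}\le e^{-\delta n/3}V.
\]
This proves the third inequality. Finally, $z_0+B/2\subseteq K_1$, so $\vol(K_1+rB)\le(1+2r)^nv(10L)$.
\end{proof}

A \emph{cut} is a triple $(\xi,\omega,\tau)\in\R^{d+Jk}\times\{0,1\}^J\times\R$. Let $\nu$ be the product of the standard Gaussian measure, the uniform probability measure, and $e^{-\tau}d\tau$. The cut \emph{removes} $z\in\mathcal D$ if $F(z)+\tau>0$, where
\[
F(z)=\frac{\ip{\xi}{(a,b)}}{\sqrt L}+\sum_i\omega_i\phi(s_i)
+\frac{J\|a\|+\sum_it_i-d/2}{L}+\ln L.
\]
The function $F$ is convex, since $\phi$ is convex and nonincreasing. The set $\Gamma(z)$ of cuts removing $z$ has measure $\EE_{\xi,\omega}e^{F(z)}=\lambda(z)$.

Let $\Pi$ be a Poisson process with intensity $\nu$. Our random body is
\[
K=\{z\in K_1:\Pi\cap\Gamma(z)=\emptyset\}.
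\]
It is compact and convex, and $\PP(z\in K)=p(z)$ for $z\in K_1$. Dependence between points is governed by the pseudometric
\[
\Delta(z,z')^2=\frac{|a-a'|^2+|b-b'|^2}L+\sum_i\big(\phi(s_i)-\phi(s_i')\big)^2.
\]

\begin{lem}\label{lem:cuts}
For $z,z'\in K_0$, we have
\[
\nu(\Gamma(z)\cap\Gamma(z'))\le10Le^{-\Delta(z,z')^2/40}.
\]
If a nonempty set $S\subset K_0$ has at most $e^{11L}$ points, all within $\Delta$-distance $L$ of $z\in K_0$, then $\nu(\bigcap_{z'\in S}\Gamma(z'))\ge e^{-2L^2}$.
\end{lem}

\begin{proof}
We have $1/5\le\psi''\le1/4$ on $[-1/2,1/2]$. Computing the Gaussian and Bernoulli expectations gives
\begin{align*}
\EE e^{(F(z)+F(z'))/2}&\le\sqrt{\lambda(z)\lambda(z')}\,e^{-\Delta(z,z')^2/40},\\
\EE e^{2F(z)-F(z')}&\le\lambda(z)^2\lambda(z')^{-1}e^{\Delta(z,z')^2}.
\end{align*}
The cuts removing all points of a finite set $S$ have measure $\EE e^{\min_SF}$. So the first line proves the first claim. The second claim follows from the second line and the Cauchy--Schwarz inequality
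\[
\lambda(z)^2\le\EE e^{\min_SF}\sum_{z'\in S}\EE e^{2F(z)-F(z')}.\qedhere
\]
\end{proof}

\subsection{Good points}

Until the final subsection, $X$ is a deterministic periodic set with $D\le\rho/V$ points per unit volume. For $y\in\R^n$, put $\RR_y=(y-X)\cap K_1$. Thus $y\notin X+K$ exactly when all points of $\RR_y$ are removed. The \emph{weight} of a finite set $S$ is $p(S)=\sum_{z\in S}p(z)$. We use the scales
\[
m_j=\big\lceil L^{50}n^{2^{-j-1}}\big\rceil,\qquad\sigma_j=L^{10}m_j/n,\qquad
0\le j\le j^*:=\lceil\log_2\ell\rceil.
\]
Note that $\sigma_j=o(1)$, $\sigma_jJ\ge Lm_j$ and $m_{j^*}\le2L^{50}$.

\begin{defn}
Block $i$ of $z\in\mathcal D$ is \emph{regular} if $s_i\le1$, $|b_i|\le10\sqrt k$, all coordinates of $b_i$ have modulus at least $1/L$, and at least $2k/3$ of them have modulus at least $1/20$. Its type is then $(i,\eps)$, where $\eps$ is the sign vector of $b_i$.

A type is \emph{light at $y$} if the points of $\RR_y$ having a regular block of that type have total weight at most $n^{-2}$. A point $z\in\RR_y$ is \emph{rich} if, for every $j$, it has at least $2m_j$ regular blocks of light type with $s_i\le\sigma_j$. We call $y$ \emph{good} if
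\begin{itemize}
\item[(G1)] $\RR_y\subset K_0$ and $p(\RR_y)\le\rho+n$;
\item[(G2)] $|(y-X)\cap(K_1+\frac{2m_j}nB)|\le e^{5m_j}$ for every $j$;
\item[(G3)] the points of $\RR_y$ that are not rich have weight at most $n$.
\end{itemize}
\end{defn}

If $y$ is good, then $|\RR_y|\le e^{11L}$.

\begin{lem}\label{lem:good}
A uniform random $y$ is good with probability at least $1/(2\ell)$.
\end{lem}

\begin{proof}
By \eqref{eq:avg} and Markov's inequality, $p(\RR_y)\le\rho+n$ has probability at least $n/(\rho+n)\ge1/\ell$. By Lemma~\ref{lem:vol}, the inclusion in (G1) and condition (G2) fail with probability at most $e^{-L/2}$. It remains to show that (G3) fails with probability $o(1/\ell)$.

\emph{The law of one block.} The function $\lambda_i=\lambda e^{-e_i/L}$ does not depend on block $i$. Let $\TT_i$ be the set of $z\in\R^n$ with $\|a\|\le L$, $L/20\le\lambda_i\le10L$, and $s_{i'}\ge0$ for $i'\ne i$. If $\|a\|\le L$, then a regular block has $0\le t_i\le12$ and $e_i\le51k\le\sqrt L$. A point of $K_0$ lies in $\TT_i$ whenever $e_i\le L/2$. This applies to all its regular blocks. Since $\sum e_i\le Jk^2$, it also applies to at least half of all its blocks.

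Let $z$ have density $p/V$. Condition on all coordinates except $(b_i,s_i)$, in such a way that $z\in\TT_i$. With $\vartheta=\lambda_i/L\in[1/20,10]$, we have
\[
p\le\exp\big(-\lambda_i-\vartheta(|b_i|^2/2+s_i)\big).
\]
When the block is regular, the reverse inequality holds up to a constant factor. Let $f$ be the centered Gaussian density on $\R^k$ with covariance $\vartheta^{-1}I$. It gives mass at least $1/2$ to the vectors $b_i$ allowed in a regular block. Hence
\begin{equation}\label{eq:law}
\parbox{0.8\textwidth}{the conditional density of $(b_i,s_i)$ is at most $Cf(b_i)$, and it is at least $cf(b_i)$ where the block is regular.}
\end{equation}

\emph{There are many close walls.} Fix $\sigma=\sigma_j$. Call a block \emph{close} if it is regular and $s_i\le\sigma$. Let $M$ be the number of close blocks, and $M_i$ the number of those other than $i$. For $m=\sigma J/\ell^3$, \eqref{eq:law} gives
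\begin{align*}
m+1&\ge\sum_i\PP(i\text{ is close},\ M_i\le m)
\ge c\sigma\sum_i\PP(z\in\TT_i,\ M_i\le m)\\
&\ge\tfrac12c\sigma J\,\PP(z\in K_0,\ M\le m).
\end{align*}
Thus
\begin{equation}\label{eq:few}
\PP(z\in K_0,\ M\le\sigma J/\ell^3)\le C\ell^{-3}.
\end{equation}

\emph{Most close walls have light type.} Define
\[
\tilde p_i(z)=\exp\big(-\lambda_ie^{|b_i|^2/(2L)}\big)
\quad\text{if }z\in\TT_i\text{ and }|t_i|\le24,
\]
and $\tilde p_i(z)=0$ otherwise. Integrating over block $i$ first, as above, shows that $\int\tilde p_i\le CV$. So, with probability $1-o(1/\ell)$,
\begin{equation}\label{eq:star}
\RR_y\subset K_0\quad\text{and}\quad
\sum_{x'\in X}\tilde p_i(y-x')\le n^4\ \text{ for all }i.
\end{equation}

Fix $x\in X$ and $i$, and write $y=x+z$. Consider the event $\mathcal H$ that $z\in K_0$, block $i$ is close, its type is not light at $y$, and \eqref{eq:star} holds. We claim that $\PP(\mathcal H)\le C\sigma\ell/\sqrt k$.

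Write $b_i=Ru$ with $|u|=1$, and fix $u$ and all coordinates outside block $i$. Suppose that $z$ and $z'=y-x'$ lie in $K_0$ and have regular $i$th blocks of the same type. Then $\ip{b_i}{b_i'}\ge k/1200$. Consequently
\[
\ip u{b_i'}=R+\ip u{(x-x')_{b_i}}\ge2\kappa\sqrt k,\qquad\kappa=1/24000.
\]
Also, $|(x-x')_{t_i}|\le12$ and $p(z')\le\tilde p_i(z')$.

Split $[0,10\sqrt k]$ into $O(1)$ intervals $[R_0,R_0+\kappa\sqrt k]$. On each, let $H(R)$ be the sum of $\exp(-\lambda_i(z')e^{|b_i'|^2/(2L)})$ over those $x'\in X$ with
\[
z'\in\TT_i,\qquad|(x-x')_{t_i}|\le12,\qquad
R_0+\ip u{(x-x')_{b_i}}\ge\kappa\sqrt k.
\]
This index set depends neither on $R$ nor on $s_i$. Each term has logarithmic derivative at most $-\kappa\sqrt k/20$ in $R$, hence so does $H$. On $\mathcal H$ we have $n^{-2}<H(R)\le n^4$. This confines $R$ to a set of length at most $C\ell/\sqrt k$. Under $f$, the radius is independent of $u$ and has density at most $C$. The claim now follows from \eqref{eq:law}.

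By Markov's inequality, the probability that $\mathcal H$ occurs for more than $\sigma J/(2\ell^3)$ indices $i$ is at most $C\ell^4/\sqrt k\le C\ell^{-4}$. Combine this with \eqref{eq:few}, note that $\sigma_jJ/(2\ell^3)\ge2m_j$, and sum over $j$. By \eqref{eq:avg}, the weight of the points that are not rich, restricted to the event \eqref{eq:star}, has expectation at most $C\rho\ell^{-3}\ln\ell=o(n/\ell)$. Markov's inequality finishes the proof.
\end{proof}

\subsection{A hole in one cell}

A \emph{cell} is a cube $Q\subset\R^d$ of side $\delta$. Let $G$ be the set of good points in $Q$. In this subsection we assume:
\begin{itemize}
\item[(Q1)] $\vol_dG\ge\delta^d/(4\ell)$;
\item[(Q2)] at most $e^{2\eta n}$ points $x\in X$ satisfy $Q\cap(x+K_0)\ne\emptyset$.
\end{itemize}
Call $z$ and $z'$ \emph{neighbors} if $\Delta(z,z')\le L^6$. For fixed $y\in G$, let $Y_0$ be the set of $y'\in G$ for which some point of $\RR_y$ has a neighbor in $\RR_{y'}$. Let $Y\subseteq Y_0$ be the set of $y'$ for which the rich points of $\RR_y$ with a neighbor in $\RR_{y'}$ have weight at least $1$.

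\begin{lem}\label{lem:count}
We have
\[
\vol_dY_0\le e^{-n\ell/2+Cn\ln\ell}\qquad\text{and}\qquad
\vol_dY\le e^{-n\ell+Cn\ln\ell}.
\]
\end{lem}

\begin{proof}
If $z\in\RR_y$ and $y'-x'$ are neighbors, then $|y'-x_a'-a|\le L^7$. By (Q2), $Y_0$ is covered by $e^{11L+2\eta n}\le e^n$ Euclidean balls of radius $L^7$. This proves the first bound. By Lemma~\ref{lem:cover}, it also shows that $Y$ is covered by $C^d$ translates of $\frac{m_0}nB$.

We claim that, for $j<j^*$ and every translate $P$ of $\frac{m_j}nB$, the set $Y\cap P$ is covered by $C^d$ translates of $\frac{m_{j+1}}nB$. This suffices, since it gives $\vol_dY\le C^{d(j^*+1)}V_0(m_{j^*}/n)^d$.

Assume $Y\cap P\ne\emptyset$, and apply (G2) to one of its points. It follows that all $x'\in X$ with $y'-x'\in K_1$ for some $y'\in P$ belong to one list of size at most $e^{5m_j}$. For each rich $z\in\RR_y$, fix a set $I(z)$ of exactly $2m_j$ regular blocks of light type with $s_i\le\sigma_j$.

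Let $y'\in Y\cap P$, and let $z'=y'-x'\in\RR_{y'}$ be a neighbor of a rich $z$. At most $4L^{15}$ indices have $|b_i-b_i'|>1/(2L)$. At most $m_j/4$ indices have $|\phi(s_i)-\phi(s_i')|>2L^6/\sqrt{m_j}$. So at least $m_j$ indices $i\in I(z)$ have neither property. For these, the definition of $\phi$ gives
\[
\left|\ln\frac{s_i'+1/n}{s_i+1/n}\right|\le\frac{2L^8}{\sqrt{m_j}},
\qquad\text{so}\qquad
|s_i'-s_i|\le\frac{8L^{18}\sqrt{m_j}}n.
\]
Moreover, $b_i'$ has the same sign vector $\eps$ as $b_i$, and its coordinates have modulus at least $1/(2L)$. Since $\|a'\|\le L$, the maximum defining $g_i$ at $z'$ is attained at $\eps$. Thus
\[
s_i'=t_i'-k^{-1}\ip\eps{b_i'}-k^{-1}L^{-3}\ip{u_{i,\eps}}{y'-x_a'}.
\]
Here $b'$ and $t'$ depend only on $x'$, because $y'\in\R^d$. Therefore $\ip{u_{i,\eps}}{y'}$ lies in an interval of length $r=L^{22}\sqrt{m_j}/n$ that is determined by $z$, $x'$ and $i$.

Now choose $\lceil2d/m_j\rceil$ rich points $z$, each with a neighbor in $\RR_{y'}$, such that the sets of types of their blocks in $I(z)$ are disjoint. This can be done greedily. At any stage at most $5n$ types have been used, and all are light. They exclude points of weight at most $5/n$, while weight at least $1$ is available.

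Record the chosen points $z$, the corresponding $x'$, and the $m_j$ indices found above for each of them. The number of possible records is at most
\[
\big(e^{11L}e^{5m_j}2^{2m_j}\big)^{\lceil2d/m_j\rceil}\le C^d.
\]
Two points $y',y''$ with the same record satisfy $|A(y'-y'')|\le r\sqrt{2d}$ for a matrix $A$ as in \eqref{eq:det} that depends only on the record. Since $kr\le m_{j+1}/n$, Lemma~\ref{lem:cover} proves the claim.
\end{proof}

\begin{lem}\label{lem:cell}
Assume (Q1) and (Q2). Let $\Omega$ be a set of cuts such that $\nu(\Gamma(z)\setminus\Omega)\le e^{-\sqrt n}$ for all $y\in G$ and $z\in\RR_y$. If $C_0$ is large enough, then, with probability at least $e^{-\delta n}$, there is a $y\in G$ such that every point of $\RR_y$ is removed by a cut in $\Pi\cap\Omega$.
\end{lem}

\begin{proof}
Write $\Pi$ as the union of independent processes $\Pi_1,\Pi_2$ with intensities $(1-1/n)\nu$ and $\nu/n$.

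For $y\in G$, repeat the following step, making choices according to a fixed ordering of $X$. If the remaining points of $\RR_y$ within $\Delta$-distance $L$ of one of them have weight more than $L^{11}$, set them aside as a \emph{group}. At most $n\ell/L^{11}$ groups arise. Let $S_y$ be the set of points that remain. For $z\in S_y$, put
\[
\Gamma_y(z)=(\Gamma(z)\cap\Omega)\setminus
\bigcup\{\Gamma(z'):z'\in\RR_y,\ \Delta(z,z')>L\}.
\]
For any one cut, the points $z\in S_y$ whose $\Gamma_y(z)$ contains it have weight at most $L^{11}$. By Lemma~\ref{lem:cuts}, $\nu(\Gamma_y(z))\ge\lambda(z)-1/n$.

Say that $z\in S_y$ is \emph{hit} if $\Pi_1$ meets $\Gamma_y(z)$. This fails with probability at most $e^{11L/n}p(z)$, and $p(z)\le e^{-L/10}$. By Harris' inequality,
\begin{equation}\label{eq:harris}
\PP(\text{all points of }S\text{ are hit})\ge e^{-(1+1/\ell)p(S)}
\qquad(S\subseteq S_y).
\end{equation}
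Let $A_y$ be the event that all points of $S_y$ are hit.

Fix $y,y'\in G$. Let $S'$ consist of the points of $S_y$ with no neighbor in $\RR_{y'}$, and let $A'$ be the event that they are all hit. Put
\[
O=\bigcup_{z\in S'}\Gamma_y(z)\ \cap\bigcup_{z'\in S_{y'}}\Gamma_{y'}(z').
\]
Lemma~\ref{lem:cuts} gives $\nu(O)\le e^{23L-L^{12}/40}$. Given $\Pi_1\cap O$, the events $A'$ and $A_{y'}$ are independent. Suppose that $\Pi_1\cap O$ has $m$ cuts. They hit points of $S'$ of weight at most $mL^{11}$. By Harris' inequality and \eqref{eq:harris}, the conditional probability of $A'$ is at most $e^{2mL^{11}}\PP(A')$. The same holds for $A_{y'}$. Since $\EE e^{4mL^{11}}\le\exp(\nu(O)e^{4L^{11}})\le2$, we get $\PP(A'\cap A_{y'})\le2\PP(A')\PP(A_{y'})$. Applying Harris' inequality and \eqref{eq:harris} once more,
\[
\frac{\PP(A_y\cap A_{y'})}{\PP(A_y)\PP(A_{y'})}
\le2e^{(1+1/\ell)p(S_y\setminus S')}.
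\]

The right side equals $2$ for $y'\notin Y_0$. It is at most $2e^{2n}$ on $Y_0\setminus Y$ by (G3), and at most $2e^{\rho+2n}$ on $Y$ by (G1). By Lemma~\ref{lem:count} and (Q1), its average over $y'\in G$ is at most $3$ once $C_0$ is large. Thus $U=\int_G\mathbf 1_{A_y}\PP(A_y)^{-1}dy$ satisfies $\EE U^2\le3(\EE U)^2$. So some $A_y$ occurs with probability at least $1/3$.

Condition on $\Pi_1$ and fix such a $y$. By Lemma~\ref{lem:cuts}, each group is removed by a single cut of $\Pi_2\cap\Omega$ with probability at least $e^{-3L^2}$. By Harris' inequality, all groups are removed with probability at least $\exp(-3n\ell L^{-9})\ge3e^{-\delta n}$.
\end{proof}

\subsection{Many cells}

Set
\begin{gather*}
\alpha=(L+1)^{-1/2},\qquad\beta=\sqrt{1-\alpha^2},\qquad
N=(1+\alpha^2)^{d/2}e^{\eta n},\\
W=\{h\in\delta\mathbb Z^d:|h|\le(\alpha+\delta)\sqrt d\}.
\end{gather*}
For $h\in W$, let $Q_h=h+[-\delta/2,\delta/2]^d$. These cells cover $\B(o,\alpha\sqrt d)$ and lie in $\B(o,(\alpha+2\delta)\sqrt d)$. Bounding the density of $\alpha\gamma$ on the latter ball gives
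\begin{equation}\label{eq:W}
1/|W|\le e^{n/L^7}\,\PP(\alpha\gamma\in Q_h)\qquad(h\in W).
\end{equation}

Call a set $X_0\subset\R^n$ \emph{deficient} if it lies in $\B(o,n)$, has at most $N$ points, and has the following property: with probability at least $1-\exp(-Ne^{\eta n})$, at least $e^{-2\delta n}|W|$ of the cells $Q_h$ are not contained in $X_0+K$.

\begin{lem}\label{lem:many}
After a suitable translation, $X$ contains a deficient set $X_0$ such that fewer than $e^{-2\delta n}|W|$ of the cells meet $(X\setminus X_0)+K_1$.
\end{lem}

\begin{proof}
Translate $X$ by a uniform random vector. Let $X^*$ consist of the $x\in X$ with $-(x_b,x_t)\in Z$. Only for these can $x+K_1$ meet $\R^d$. By Lemma~\ref{lem:vol}, $D\vol Z\le e^{4\delta n}/V_0$. Put
\[
X_0=\{x\in X^*:|x_a|^2\le(1+\alpha^2+\eta)d\}.
\]
Then $\EE|X_0|\le Ne^{-\eta n/3}$. If $x\notin X_0$ and $x+K_1$ meets $Q_h$, then $a=h-x_a$ satisfies $|a|\le(1+\delta)\sqrt d$ and $\ip ha\le-\eta d/3$. By \eqref{eq:avg} and concentration, such an $x$ exists with probability at most $e^{C\delta n-c\eta^2n}$. Note that $\eta^2=L^2\delta$. So, with probability $1-o(1/\ell)$, we have $|X_0|\le N$ and the asserted bound on the number of cells holds.

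\emph{Assigning cuts to cells.} For $w\in\R^d$, define
\[
\Phi(w)=\sum_{x\in X^*}e^{d-\sqrt d\,|w-x_a|}.
\]
Since $\int e^{d-\sqrt d|w|}dw\le CV_0$, we have $\EE\Phi(w)\le Ce^{4\delta n}$. Let $\VV_h$ be the set of $v\in\R^d$ such that
\begin{equation}\label{eq:V}
\Phi(-v)\le e^{3\eta n}\quad\text{and}\quad
|h-x_a-v|\le(\beta+\eta)\sqrt d\ \text{ for some }x\in X^*.
\end{equation}
Let $\Omega_h$ be the set of cuts with $\alpha\beta\xi_a\in\VV_h$, where $\xi_a$ consists of the first $d$ coordinates of $\xi$.

For any $w$, by \eqref{eq:W}, the fraction of $h\in W$ with $|h-w|\le(\beta+\eta)\sqrt d$ is at most
\begin{align*}
e^{n/L^7}\PP\big(|\alpha\gamma-w|\le(\beta+2\eta)\sqrt d\big)
&\le e^{4\eta n+d/2}\,\EE e^{-|\alpha\gamma-w|^2/(2\beta^2)}\\
&=e^{4\eta n}\beta^de^{(d-|w|^2)/2}
\le e^{4\eta n}\beta^de^{d-\sqrt d|w|}.
\end{align*}
Take $w=x_a+v$ and sum over $x\in X^*$. We obtain that
\begin{equation}\label{eq:read}
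\text{each cut lies in at most }r:=e^{7\eta n}\beta^d|W|\text{ of the sets }\Omega_h.
\end{equation}

\emph{Most cells receive almost all the cuts they need.} Call $x\in X^*$ \emph{adjacent} to $h$ if $h-x_a$ lies in the shell
\[
\mathcal A=\{a\in\R^d:\big||a|-\sqrt d\big|\le3\delta\sqrt d\}.
\]
This is so whenever $x+K_0$ meets $Q_h$. Hence $\Phi(h)\le e^{\eta n}$ implies (Q2). For adjacent $x$, put
\[
a=h-x_a,\qquad v=\alpha^2a+\alpha\beta\gamma,\qquad
\pi(h,x)=\PP_\gamma(v\notin\VV_h).
\]
We claim that, when $h$ is uniform in $W$,
\begin{equation}\label{eq:claim}
\EE\Big[\mathbf 1_{\{\Phi(h)\le e^{\eta n}\}}
\sum_{x\text{ adjacent to }h}\pi(h,x)\Big]\le e^{-c\eta^2n}.
\end{equation}

Apply \eqref{eq:avg}, fixing a point $x$ of the untranslated set and the $(b,t)$-coordinates of its translate. Then $a$ ranges over $\mathcal A$ with Lebesgue measure. Since $D\vol Z\vol_d\mathcal A\le e^{C\delta n}$, it suffices to bound by $e^{-c\eta^2n}$ the probability that $\Phi(h)\le e^{\eta n}$ and $v\notin\VV_h$. Here $a$ is uniform in $\mathcal A$ and independent of $h$ and $\gamma$.

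We have $a-v=\beta^2a-\alpha\beta\gamma$, whose mean square length is $(\beta^2+O(\delta))d$. So the second condition in \eqref{eq:V} fails with probability at most $e^{-c\eta^2n}$.

For the first condition, let $\Psi(w)=\ln\Phi(x_a+w)$, with $x_a$ the translated position. The function $\Psi$ does not depend on $a$ or $h$, and it is $\sqrt d$-Lipschitz. We have
\[
\ln\Phi(h)=\Psi(a),\qquad\ln\Phi(-v)=\Psi(a-v-h).
\]
Let $\mu$ be the median of $\Psi$ on the sphere of radius $\sqrt d$. If $\Phi(h)\le e^{\eta n}$ and $\Phi(-v)>e^{3\eta n}$, then one of these two values differs from $\mu$ by at least $\eta n$. For $\Psi(a)$, this has probability at most $e^{-c\eta^2n}$ by concentration. For the other value, \eqref{eq:W} lets us replace $h$ by $\alpha\gamma'$. This costs a factor $e^{n/L^7}$ in the probability and at most $\delta d$ in the deviation. The vector $\beta^2a-\alpha\beta\gamma-\alpha\gamma'$ is rotation invariant. As $\beta^4+\alpha^2\beta^2+\alpha^2=1$, its length is within $\eta\sqrt d/4$ of $\sqrt d$, except with probability $e^{-c\eta^2n}$. Concentration on the sphere applies again, and \eqref{eq:claim} follows because $\eta^2=L^{-6}$.

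By Markov's inequality, with probability at least $1-1/n$ over the translation and $h$, we have $\Phi(h)\le e^{\eta n}$ and $\pi(h,x)\le e^{-c\eta^2n}$ for all adjacent $x$. Suppose this holds, and let $y\in Q_h$ and $z=y-x\in K_0$. Under the normalized restriction of $\nu$ to $\Gamma(z)$, the vector $\xi_a$ has the law of $z_a/\sqrt L+\gamma$. So $\alpha\beta\xi_a$ has the law of $v$ with $\gamma$ shifted by $\alpha(y-h)/\beta$. By the Cauchy--Schwarz inequality,
\[
\nu(\Gamma(z)\setminus\Omega_h)\le10L\,e^{\delta^2n}\pi(h,x)^{1/2}\le e^{-\sqrt n}.
\]

\emph{Conclusion.} By Lemma~\ref{lem:good}, each cell satisfies (Q1) with probability at least $1/(4\ell)$. Hence, with probability at least $1/(10\ell)$, at least $|W|/(10\ell)$ cells satisfy all the hypotheses of Lemma~\ref{lem:cell} with $\Omega=\Omega_h$. Fix a translation for which this holds together with the conclusions of the first paragraph.

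Let $I$ count those of these cells in which the event of Lemma~\ref{lem:cell} occurs. None of the counted cells is contained in $X_0+K$, and
\[
\EE I/4\ge e^{-\delta n}|W|/(40\ell)\ge e^{-2\delta n}|W|.
\]
The restrictions of $\Pi$ to the atoms of the algebra generated by the sets $\Omega_h$ are independent. So \eqref{eq:finner} applies, with $r$ from \eqref{eq:read}. Finally,
\[
\beta^{-d}=(1+\alpha^2)^{d/2}(1-\alpha^4)^{-d/2}
\ge(1+\alpha^2)^{d/2}e^{n/(3L^2)}.
\]
Since $\eta=L^{-3}$, this gives $\EE I/(4r)\ge Ne^{\eta n}$. Thus $X_0$ is deficient.
\end{proof}

\subsection{All arrangements at once}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Partition $\R^n$ into congruent cubes of diameter $n^{-2n-2}$. At most $e^{n^3}$ of them meet $\B(o,n)$. The \emph{pattern} of a deficient set is the family of cubes it meets. There are at most $e^{n^3(N+1)}$ patterns. Choose one deficient representative for each pattern that occurs.

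By Lemma~\ref{lem:vol}, $\EE\vol K\ge(1-1/n)V$, while always $\vol K\le e^{10L}V$. Hence $\vol K\ge(1-2/n)V$ with probability at least $e^{-10L}/n$. This exceeds $\exp(n^3(N+1)-Ne^{\eta n})$. We may therefore fix a realization with $\vol K\ge(1-2/n)V$ such that, for every representative $X_0'$, at least $e^{-2\delta n}|W|$ cells are not contained in $X_0'+K$.

We have $K\subset\B(o,n)$ and $\vol K\ge1$. The inradius of a convex body is at least its volume divided by its surface area, so $K$ contains a ball of radius $n^{-2n}$. Let $K'$ be the image of $K$ under the homothety of ratio $1-n^{-2}$ about the center of this ball. Then
\[
K'+\B(o,n^{-2n-2})\subseteq K\subseteq K_1,\qquad\vol K'\ge(1-3/n)V.
\]

Suppose that $X+K'=\R^n$ for a periodic set $X$ with at most $\rho/V$ points per unit volume. Translate $X$ and take $X_0$ as in Lemma~\ref{lem:many}. Let $X_0'$ be the representative of its pattern. All but fewer than $e^{-2\delta n}|W|$ cells lie in $X_0+K'\subseteq X_0'+K$, a contradiction. Therefore
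\[
\theta(K')\ge(1-3/n)\rho\ge n\ln n-(C_0+1)n\ln\ln n.
\]
The asymptotic formula for $\Theta_n$ follows from this and \eqref{eq:rogers}.
\end{proof}

\end{document}
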